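\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{Thm}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cH{\mathcal H}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}
\begin{document}
\title{Convergence of multiphase nonlocal threshold dynamics to Brakke flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that threshold dynamics driven by the fractional Laplacian of order $\alpha\in(1,2]$ converges, along subsequences, to multiphase motion by mean curvature. The result holds in every dimension, for any number of phases and for all time, with no assumption on the discrete solutions. The limit is a Brakke flow with quantized density, and its mean curvature vector transports the phases. The proof uses neither a comparison principle nor a monotonicity formula. It rests on an estimate showing that the discrete fronts are flat at the scale of the kernel outside a set of polynomially small area.
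\end{abstract}
\maketitle

\section*{Introduction}

This paper concerns threshold dynamics with long-range kernels and more than two phases. Caffarelli and Souganidis \cite{CS} proved that alternating fractional diffusion of order $\alpha\in[1,2)$ with thresholding moves the boundary of a set by mean curvature. Their argument depends on the comparison principle, which is lost when three phases meet. We show that, for $\alpha\in(1,2]$, the scheme still produces motion by mean curvature, through all singularities and changes of topology.

We first describe the scheme. Let $N\ge2$, let $P$ be the kernel on $\R^N$ with Fourier transform $e^{-|\xi|^\alpha}$, and set
\begin{equation}\label{scale}
J=\eps^{-N}P(\cdot/\eps),\qquad h=\frac{c_1}{4c_2}\eps^2,\qquad
c_1=\int|z_1|P\,dz,\quad c_2=\int P(0,z')\,dz'.
\end{equation}
Thus $J$ is the fractional heat kernel at time $\eps^\alpha$, and $h$ is the time step. The surface tensions of the $M$ phases form a symmetric matrix $(\sigma_{ij})$ with zero diagonal such that
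\begin{equation}\label{sigma}
\sigma_{ik}<\sigma_{ij}+\sigma_{jk}\ \text{ if }j\notin\{i,k\},\qquad
\sum\sigma_{ij}a_ia_j\le0\ \text{ if }\sum a_i=0 .
\end{equation}
These are the usual conditions of Esedo\=glu and Otto \cite{EO}. Equal tensions satisfy them.

Let $\chi^0_1,\dots,\chi^0_M$ be the characteristic functions of a partition of $\R^N$ into sets of finite perimeter, all but the last bounded. Given $\chi^n$, the partition $\chi^{n+1}$ assigns each point $x$ to a phase $i$ which minimizes
\[
\sum_j\sigma_{ij}\,J*\chi^n_j(x).
\]
Ties are broken by any measurable rule. For $M=2$ and $\alpha<2$ this is the scheme of \cite{CS}, up to a constant change of the time scale. For $\alpha=2$ and equal tensions it is the algorithm of Merriman, Bence and Osher \cite{MBO}.

The energy measure of the discrete front is
\[
\mu^n=\frac1{c_1\eps}\sum_{i,j}\sigma_{ij}\,\chi_i^n\,(J*\chi^n_j)\,dx .
\]
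We write $\chi^h(t)=\chi^n$ and $\mu^h_t=\mu^n$ for $nh\le t<(n+1)h$. For a partition $\chi(t)$ into sets $\Omega_i(t)$ of finite perimeter, the corresponding measure is
\[
m_t=\sum_{i<j}\sigma_{ij}\,\cH^{N-1}\llcorner\big(\partial^*\Omega_i(t)\cap\partial^*\Omega_j(t)\big).
\]

Our main result is the following.

\begin{Thm}
Let $N\ge2$ and $\alpha\in(1,2]$, and assume \eqref{sigma}. Every sequence $h\to0$ has a subsequence along which $\chi^h(t)-\chi(t)\to0$ in $L^1$, locally uniformly in $t\ge0$, and $\mu^h_t\to\mu_t$ weakly for every $t\ge0$. The limits have the following properties.

{\rm(i)} $\chi(t)$ is a partition of finite perimeter, $\frac12$-H\"older continuous in $t$ for the $L^1$ distance. Moreover $\chi(0)=\chi^0$, $\mu_0=m_0$, and $\mu_t\ge m_t$ for all $t$.

{\rm(ii)} For a.e.\ $t$, $\mu_t=\theta\,\cH^{N-1}\llcorner\Gamma_t$, where $\Gamma_t$ is countably $(N-1)$-rectifiable and $\theta$ takes values in the set $\Theta$ of finite sums of the $\sigma_{ij}$. There is $H\in L^2(d\mu_t\,dt)$, normal to $\Gamma_t$, such that for a.e.\ $t$
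\[
\int\dv_{\Gamma_t}X\,d\mu_t=-\int H\cdot X\,d\mu_t\qquad\text{for all }X\in C^1_c(\R^N;\R^N).
\]

{\rm(iii)} For all $0\le t_1<t_2$ and all nonnegative $\zeta\in C_c^\infty(\R^N\times[0,\infty))$,
\[
\int\zeta\,d\mu_t\Big|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\big(-\zeta|H|^2+H\cdot D\zeta+\partial_t\zeta\big)\,d\mu_t\,dt .
\]

{\rm(iv)} For each $i$, $\partial_t\chi_i+H\cdot D\chi_i=0$ as measures in $\R^N\times(0,\infty)$.
\end{Thm}

If $\sigma_{ij}=1$ for $i\ne j$, then (ii) and (iii) say that $\mu_t$ is an integral Brakke flow. The identity in (ii) contains the balance of tensions at junctions. Property (iv) rules out the sudden disappearance of a phase, which Brakke's inequality alone would allow.

We do not claim that $\mu_t=m_t$ in general, or that the limit is unique after singularities form. Both hold as long as there is a classical solution which is calibrated in the sense of Fischer, Hensel, Laux and Simon \cite{FHLS}. The definition is recalled in Section~1.

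\begin{Cor}
If a calibrated flow $\bar\chi$ on $[0,T]$ starts from $\chi^0$, then, for $t\le T$, the whole family $\chi^h(t)$ converges to $\bar\chi(t)$ and $\mu^h_t$ converges to its interface measure $m_t$. This applies to the regular planar networks of \cite{FHLS} before their first change of topology.
\end{Cor}

The main step of the proof is to show that, at scale $\eps$, the discrete front looks like a hyperplane separating two phases, outside a set of area $O(\eps^a)$. It has two ingredients. The first is an identity: up to translations, each normal component of the stress tensor of the energy is the expected defect in the triangle inequality along a certain random triangle. The stress is therefore almost nonnegative, and it degenerates only at flat fronts. The second is a small expanding vector field, obtained from a Monge--Amp\`ere equation. Testing the first variation with it shows that the stress has to degenerate along most of the front.

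The power rate is needed because of the tails of the kernel. When $\alpha<2$, the second moment of $P$ is infinite and $zP$ is not a multiple of $DP$. The flux of energy is then not given by the Euler--Lagrange equation of the scheme, as it is for the Gaussian, and we identify it from the geometry of the discrete fronts. We do use the finite first moment of $P$, and we prove nothing for $\alpha\le1$.

For two phases and rapidly decaying kernels, convergence to the level set flow is due to Evans \cite{E}, Barles and Georgelin \cite{BG}, and Ishii, Pires and Souganidis \cite{IPS}. Esedo\=glu and Otto \cite{EO} found the variational structure of the multiphase scheme and the $\Gamma$-limit of its energy. We use that structure and their subadditivity argument.

The closest earlier results are those of Laux and Otto \cite{LO1,LO2}. For the Gaussian kernel they obtained a distributional solution and Brakke's inequality, \emph{assuming} that the time-integrated energies converge to the energy of the limit partition. See also Laux and Lelmi \cite{LL}. Fuchs and Laux \cite{FL} verified this assumption for two phases and mean convex data.

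For the scalar Allen--Cahn equation, convergence to an integral Brakke flow was proved by Ilmanen \cite{I} and Tonegawa \cite{T}. Laux and Takasao \cite{LT} recently treated a multiphase Allen--Cahn system, and De Gennaro and Stuvard \cite{DS} studied the Brakke structure of flat flows. Multiphase Brakke flows were constructed by Kim and Tonegawa \cite{KT} and, with property (iv), by Stuvard and Tonegawa \cite{ST}.

Several tools come from elsewhere. Testing a nonnegative tensor with a solution of the Monge--Amp\`ere equation is an idea of Serre \cite{Se}. Our density bound follows the projection method for anisotropic Michael--Simon inequalities; see De Philippis and Pigati \cite{DP} and, for later developments, \cite{FT,DGPR}. Quantization uses Allard's strong constancy argument \cite{A2}. The derivation of (iv) follows Mugnai and R\"oger \cite{MR}, and the computation behind the Corollary is that of \cite{FHLS}.

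Section~1 collects notation and the basic variational estimates. In Section~2 we deduce the Theorem and the Corollary from two consistency statements. The flatness estimate is proved in Section~3, and the consistency in Section~4.

\section{Preliminaries}

Constants $c,C$ may depend on $N,\alpha,\sigma$ and $\chi^0$. The time step is always small, and $o(\cdot)$ refers to $h\to0$. We set
\[
b=\frac{\alpha-1}2,\qquad\kappa=\frac1{c_1\eps},\qquad\text{so that}\quad\kappa h=\frac\eps{4c_2}.
\]
We fix a smooth radial probability density $\eta$ with $\{\eta>0\}=B_1$, and write $\eta_r=r^{-N}\eta(\cdot/r)$.

We recall the standard properties of the stable kernel. It is positive and radially decreasing, and
\begin{equation}\label{decay}
|D^kP(z)|\le C(1+|z|)^{-N-\alpha-k}\qquad(0\le k\le3).
\end{equation}
Let $\gamma$ be the standard Gaussian density. By subordination there is a probability measure $\pi$ on $(0,\infty)$ with
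\begin{equation}\label{mix}
P(z)=\int\lambda^{-N}\gamma(z/\lambda)\,d\pi(\lambda),\qquad\int\lambda^{1+b}\,d\pi<\infty .
\end{equation}
We denote by $K$ the fractional heat kernel at time $\eps^\alpha/2$. It is a dilate of $J$, and $K*K=J$.

By \eqref{sigma} and Schoenberg's embedding theorem, there is a subset $\cA=\{p_1,\dots,p_M\}$ of a Euclidean space with $|p_i-p_j|^2=\sigma_{ij}$ and $p_M=0$. We identify a partition with the map $u=\sum p_i\chi_i$ and put
\[
d(x,y)=|u(x)-u(y)|^2 .
\]
Then $d$ satisfies the triangle inequality. Moreover,
\begin{equation}\label{major}
|p_k-J*u|^2-|p_i-J*u|^2=\sum_j(\sigma_{kj}-\sigma_{ij})J*\chi_j\ge\sigma_{ik}(2J*\chi_i-1).
\end{equation}
Hence $u^{n+1}(x)$ is a point of $\cA$ nearest to $J*u^n(x)$, and it equals $p_i$ if $J*\chi^n_i(x)>\frac12$. In particular, if $u^0$ vanishes outside $B_{R_0}$, then so does every $u^n$. It follows that $\mu^n(\R^N\setminus B_{R_0+1})\le C\eps^{\alpha-1}$.

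The total mass of $\mu^n$ is $E(u^n)$, where
\[
E(u)=\kappa\iint J(x-y)\,d(x,y)\,dx\,dy=2\kappa\int\big(|u|^2-|K*u|^2\big).
\]
Expanding the squares gives
\[
E(v)+2\kappa\|K*(v-u)\|_2^2-E(u)=2\kappa\int\big(|v-J*u|^2-|u-J*u|^2\big).
\]
So $u^n$ minimizes $E(v)+2\kappa\|K*(v-u^{n-1})\|_2^2$ among $\cA$-valued maps $v$. Set $U^n=K*u^n$ and, for $n\ge1$,
\begin{gather*}
w^n=u^n-u^{n-1},\qquad g^n=|u^{n-1}-J*u^{n-1}|^2-|u^n-J*u^{n-1}|^2\ge0,\\
W^n=K*w^n,\qquad\ell^n=\frac{2\kappa}hg^n,\qquad q^n=\frac{2\kappa}h|W^n|^2 .
\end{gather*}
Then $E(u^{n-1})-E(u^n)=h\int(\ell^n+q^n)$. Slicing along lines and the triangle inequality give $E(u^0)\le E_0:=m_0(\R^N)$. With
\[
\Lambda_n=1+\int\big(q^n+q^{n+1}+\ell^{n+1}\big)\qquad(n\ge1),
\]
we therefore have
\begin{equation}\label{diss}
E(u^n)\le E_0,\qquad h\sum_{n\ge1}(\Lambda_n-1)\le2E_0,\qquad
\int\big(g^{n+1}+|W^n|^2+|W^{n+1}|^2\big)\le C\eps^3\Lambda_n .
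\end{equation}

From now on $d$ refers to one of the $u^n$. The function $y\mapsto\int d(x,x+y)\,dx$ is subadditive, and its mean over $B_{2\eps}$ is at most $C\eps$. For $|y|\le\eps$, write $y=z+(y-z)$ and average over $z\in B_\eps$. Then subdivide longer vectors. This gives
\begin{equation}\label{transl}
\int d(x,x+y)\,dx\le C(\eps+|y|).
\end{equation}

For $X\in C_c^\infty(\R^N;\R^N)$ let $u_s=u\circ(\mathrm{Id}+sX)^{-1}$. The derivative of $E(u_s)$ at $s=0$ is
\begin{multline*}
\delta E(u;X)=\kappa\iint d(x,y)\big[J(x-y)(\dv X(x)+\dv X(y))\\
+DJ(x-y)\cdot(X(x)-X(y))\big]\,dx\,dy .
\end{multline*}
We define the stress tensor by
\begin{equation}\label{stress}
\begin{split}
T(x)&=\kappa\int d(x,x+z)\big(2J(z)I+DJ(z)\otimes z\big)\,dz\\
&=\kappa\iint d(x,x+\lambda\eps z)(2I-z\otimes z)\gamma(z)\,dz\,d\pi(\lambda).
\end{split}
\end{equation}
By \eqref{transl}, $\|T\|_1\le C$. If $|DX|\le C$ and $|D^2X|\le C/(L\eps)$, then
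\[
|X(x+z)-X(x)-DX(x)z|\le C|z|\,(|z|/L\eps)^b .
\]
For such fields \eqref{decay} and \eqref{transl} yield
\begin{equation}\label{freeze}
\Big|\delta E(u^n;X)-\int T:DX\Big|\le CL^{-b}.
\end{equation}

Each of the two parts of the dissipation controls the first variation. To state this, let
\begin{gather*}
f^n=4\kappa(DU^n)^{\mathsf T}W^n,\qquad A^n=4\kappa h(DU^n)^{\mathsf T}DU^n,\\
Q^n(X)=\kappa h\iint d(x,x+z)\,D^2J(z)X(x)\cdot X(x)\,dz\,dx .
\end{gather*}

\begin{lem}\label{var}
For $n\ge1$ we have $\|A^n\|_1\le C$, $\|f^n\|_1\le C\Lambda_n^{1/2}$, and
\begin{gather}
\Big|\delta E(u^n;X)-\int f^n\cdot X\Big|\le C\eps\Lambda_n^{1/2}\|DX\|_\infty,\label{EL}\\
q^n\ge-f^n\cdot X-\tfrac12A^nX\cdot X,\label{lowq}\\
\int_{\supp X}\ell^{n+1}\ge-\delta E(u^n;X)-Q^n(X)-C_X\eps,\label{lowl}
\end{gather}
where $C_X$ depends on $\|X\|_{C^1}$.
\end{lem}

\begin{proof}
We drop the index $n$. By \eqref{transl}, $\|u(\cdot-z)-U\|_2\le C(\eps+|z|)^{1/2}$. Since $\int DK=0$, this gives $\|DU\|_2\le C\eps^{-1/2}$, and the bounds on $A$ and $f$ follow. Inequality \eqref{lowq} is Young's inequality.

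The minimality of $u$ gives $\delta E(u;X)=4\kappa\int W\cdot K*(Du\,X)$, where
\[
K*(Du\,X)(x)=\int\big(u(y)-U(x)\big)\big[DK(x-y)\cdot X(y)-K(x-y)\dv X(y)\big]\,dy .
\]
This differs from $DU(x)X(x)$ by at most
\[
C\|DX\|_\infty\int\big(K+|z||DK|\big)\,|u(x-z)-U(x)|\,dz,
\]
whose $L^2$ norm is at most $C\eps^{1/2}\|DX\|_\infty$. Now \eqref{diss} gives \eqref{EL}.

Finally, $g^{n+1}\ge|u-J*u|^2-|u_h-J*u|^2$, and the right side vanishes outside $\supp X$. Hence $h\int_{\supp X}\ell^{n+1}\ge2\kappa(\Phi(0)-\Phi(h))$, where
\begin{align*}
\Phi(s)&=\iint|u_s(x)-u(y)|^2J(x-y)\\
&=\iint d(x,y)\,J(x+sX(x)-y)\det(I+sDX(x)).
\end{align*}
By symmetry, $2\kappa\Phi'(0)=\delta E(u;X)$. By \eqref{decay} and \eqref{transl}, $|\kappa h\,\Phi''(s)-Q(X)|\le C_X\eps$ for $0\le s\le h$. Taylor's formula gives \eqref{lowl}.
\end{proof}

We use two classical theorems. The first is Allard's rectifiability theorem \cite{A1}: an $(N-1)$-varifold with locally bounded first variation, whose weight has positive lower $(N-1)$-density almost everywhere, is rectifiable.

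The second is a special case of the existence theorem of Caffarelli, Nirenberg and Spruck \cite{CNS}. If $k\ge2$ and $\beta$ is smooth on $\R^k\times\R^k$ with $0<\beta\le1$, then
\[
\det D^2\varphi=\beta(x,D\varphi)\ \text{ in }B_3,\qquad\varphi=0\ \text{ on }\partial B_3,
\]
has a smooth convex solution. The subsolution that their theorem requires is $(|x|^2-9)/2$.

It remains to recall calibrations. Let $\bar\chi(t)$, $0\le t\le T$, be partitions of finite perimeter. We assume that the phases are relatively open in $\R^N\times[0,T]$ and that each of their connected components meets $\{t=0\}$. The flow is \emph{calibrated} \cite{FHLS} if there are compactly supported continuous vector fields $\xi_1,\dots,\xi_M,X$, with $D\xi_i$, $\partial_t\xi_i$ and $DX$ continuous, such that the following holds for $i\ne j$. The field $\xi=(\xi_i-\xi_j)/\sigma_{ij}$ is the unit normal from phase $i$ to phase $j$ on their interface. If $\rho$ is the distance to that interface, truncated at $1$, then
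\begin{equation}\label{calib}
\begin{gathered}
|\xi|\le1-c\rho^2,\qquad\big|(\partial_t+X\cdot D)|\xi|^2\big|\le C\rho^2,\\
|(\partial_t+X\cdot D)\xi+(DX)^{\mathsf T}\xi|+|X\cdot\xi+\dv\xi|\le C\rho .
\end{gathered}
\end{equation}
It is proved in \cite{FHLS} that strong solutions of the planar network flow are calibrated when the $\sigma_{ij}$ are the edge lengths of a nondegenerate simplex. Such tensions satisfy \eqref{sigma}.

\section{The proof of the convergence}

The Theorem rests on two propositions. The first identifies the limit at a fixed time.

\begin{prop}\label{static}
Let $h\to0$ and $n=n(h)\ge1$. Assume that $\Lambda_n$ stays bounded and that $\mu^n\to\mu$ weakly. Then $\mu=\theta\,\cH^{N-1}\llcorner\Gamma$, with $\Gamma$ countably rectifiable and $\theta\in\Theta$. If $\nu$ is the unit normal to $\Gamma$, then, for $X\in C_c^\infty$,
\begin{equation}\label{three}
\begin{gathered}
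\delta E(u^n;X)\to\int\dv_\Gamma X\,d\mu,\\
\int A^nX\cdot X\to\int(X\cdot\nu)^2\,d\mu,\qquad Q^n(X)\to\frac12\int(X\cdot\nu)^2\,d\mu .
\end{gathered}
\end{equation}
\end{prop}

The second is a local balance of energy. It involves the densities
\begin{align*}
e^n&=2\kappa\big(K*|u^n|^2-|U^n|^2\big)=\kappa\iint K(y)K(y')\,d(\cdot-y,\cdot-y')\,dy\,dy',\\
\tilde e^n&=2\kappa\big(|u^n|^2-2u^n\cdot J*u^n+|U^n|^2\big)=2\mu^n-e^n+2\kappa(K-J)*|u^n|^2 .
\end{align*}
Both are asymptotic to $\mu^n$. Indeed, a change of variables, \eqref{transl}, and the bound $|(K-J)*\zeta|\le C\eps^{1+b}\|\zeta\|_{C^2}$ give
\begin{equation}\label{same}
\Big|\int\zeta e^n-\int\zeta\,d\mu^n\Big|+\Big|\int\zeta\tilde e^n-\int\zeta\,d\mu^n\Big|\le C\eps^b\|\zeta\|_{C^2}.
\end{equation}

\begin{prop}\label{balance}
Uniformly in $n\ge1$ and $\|\zeta\|_{C^2}\le1$,
\[
\int\zeta(\tilde e^{n+1}-\tilde e^n)=-h\int\big(\zeta(\ell^{n+1}+q^{n+1})+f^{n+1}\cdot D\zeta\big)+o(h)\Lambda_n .
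\]
\end{prop}

Both are proved in Section~4. We take them for granted here.

\begin{proof}[Proof of the Theorem]
A superscript $h$ denotes piecewise constant interpolation in time. We pass to subsequences without comment.

\emph{Compactness of the phases.} Choose smooth compactly supported functions $\Psi_i$ with $\Psi_i=\delta_{ij}$ near $p_j$. By \eqref{transl}, $\|\Psi_i(U^n)-\chi^n_i\|_1\le C\eps$. Since $\dist(U^n,\cA)^2\le e^n/2\kappa$,
\begin{equation}\label{time}
\begin{split}
|\Psi_i(U^n)-\Psi_i(U^{n-1})|&\le C\dist(U^n,\cA)|W^n|+C|W^n|^2\\
&\le Ch\big((e^nq^n)^{1/2}+\eps q^n\big).
\end{split}
\end{equation}
Thus $\|\chi^h(t)-\chi^h(s)\|_1\le C|t-s|^{1/2}+C\eps$. Together with \eqref{transl}, this gives the convergence of $\chi^h$ to a H\"older continuous family of partitions of finite perimeter with $\chi(0)=\chi^0$.

\emph{Compactness of the measures.} For smooth compactly supported $\zeta\ge0$, fixed $z$ and $k\in\mathbb N$, the triangle inequality and \eqref{transl} give
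\[
\frac1\eps\int\zeta\,d(x,x+\eps z)\,dx\ge\frac1{k\eps}\int\zeta\,d(x,x+k\eps z)\,dx-C_{z,\zeta}\,k\eps .
\]
At time $t$, let $h\to0$ with $k\eps\to s$, and then let $s\to0$. By slicing, the lower limit of the right side is at least $\int\zeta|z\cdot\nu|\,dm_t$. We integrate against $P(z)\,dz/c_1$ and use Fatou's lemma. It follows that every weak limit of $\mu^h_t$ dominates $m_t$. In the same way, every weak limit of $\mu^0$ or $\mu^1$ dominates $m_0$. Their masses are at most $E_0$, so both converge to $m_0$.

By Proposition~\ref{balance}, Lemma~\ref{var} and \eqref{diss}, the functions $t\mapsto\int\zeta\tilde e^h(t)$ have uniformly bounded variation on bounded intervals. Helly's theorem and \eqref{same} give $\mu_t^h\to\mu_t$ for all $t$. This proves (i).

\emph{The curvature.} By Fatou's lemma, $\liminf\Lambda^h(t)<\infty$ for a.e.\ $t$. At such times Proposition~\ref{static} gives the form of $\mu_t$ stated in (ii).

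Let $X\in C_c^\infty(\R^N\times(0,\infty);\R^N)$. The three quantities in \eqref{three} are bounded functions of $t$. For each fixed $\Lambda$, their differences from the asserted limits, multiplied by $\mathbf 1_{\{\Lambda^h(t)\le\Lambda\}}$, tend to zero for a.e.\ $t$. On a bounded interval, the set $\{\Lambda^h>\Lambda\}$ has measure at most $C/\Lambda$. So \eqref{three} holds in $L^1(dt)$.

Let $\mu=\mu_t\,dt$. Let $\mathcal L$ and $\mathcal Q$ be weak limits of $\ell^h\,dx\,dt$ and $q^h\,dx\,dt$; their masses are at most $E_0$. Lemma~\ref{var} gives
\begin{equation}\label{dual}
\min\{\mathcal L(\supp X),\mathcal Q(\supp X)\}\ge-\int\dv_{\Gamma_t}X\,d\mu-\frac12\int(X\cdot\nu)^2\,d\mu .
\end{equation}
Applying this to multiples of $X$, we get $|\int\dv_{\Gamma_t}X\,d\mu|\le C\|X\cdot\nu\|_{L^2(\mu)}$. The Riesz theorem provides a normal field $H$ as in (ii). By \eqref{EL}, $f^h\,dx\,dt\to-H\mu$. For an open set $O$, approximate $H\mathbf 1_O$ in $L^2(\mu)$ by fields supported in $O$. Then \eqref{dual} shows that $\mathcal L$ and $\mathcal Q$ each dominate $\frac12|H|^2\mu$.

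\emph{Brakke's inequality.} Apply Proposition~\ref{balance} to $\zeta(\cdot,nh)$ and sum over the steps $n\ge1$ between $t_1$ and $t_2$. The errors add up to $o(1)$ by \eqref{diss}. The term containing $f^h$ converges, because $\|f^h(t)\|_1$ is bounded in $L^2_{\rm loc}(dt)$. Lower semicontinuity of the dissipation, together with $\mathcal L+\mathcal Q\ge|H|^2\mu$, gives (iii). The same summation, for $\zeta$ of either sign supported in $\{t>0\}$, gives
\begin{equation}\label{cont}
\partial_t\mu+\dv(H\mu)=-\mathcal L-\mathcal Q .
\end{equation}

\emph{The transport of the phases.} By \eqref{time} and \eqref{same}, $|\iint\chi_i\,\partial_t\zeta|\le C\|\zeta\|_{L^2(\mu)}$. By (i), $|D\chi_i|\le C\mu$. Thus $\chi_i$ is locally $BV$ in space-time, and its space-time gradient is absolutely continuous with respect to $\mu$.

Let $\{F=0\}$ be a piece of a $C^1$ hypersurface in space-time, with $(DF,\partial_tF)\ne0$. Test \eqref{cont} with $\zeta\,\tau\beta(F/\tau)$, where $\beta\in C^1_c(\R)$ and $\beta'(0)=1$. Letting $\tau\to0$ gives $\partial_tF+H\cdot DF=0$ $\mu$-a.e.\ on $\{F=0\}$. Up to a null set, the reduced boundary of $\{\chi_i=1\}$ is covered by countably many such pieces, with matching normals. This proves (iv).
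\end{proof}

\begin{proof}[Proof of the Corollary]
Take any limit $(\chi,\mu_t)$. On the interface of $\chi$ between phases $i<j$, let $\nu$ point from $i$ to $j$, and write $\xi=(\xi_i-\xi_j)/\sigma_{ij}$ and $H=V\nu$. Put
\[
\mathcal R(t)=(\mu_t-m_t)(\R^N)+\int(1-\xi\cdot\nu)\,dm_t=\mu_t(\R^N)-\sum_i\int\chi_i\dv\xi_i .
\]
Then $\mathcal R(0)=0$, and (ii)--(iv) give
\[
\mathcal R(t)\le\int_0^t\!\!\int\big(-|H|^2+H\cdot X+\dv_{\Gamma_s}X\big)\,d\mu_s\,ds
-\int_0^t\!\!\int\big(V\dv\xi+\partial_t\xi\cdot\nu\big)\,dm_s\,ds .
\]
The first integrand is bounded above, so the measure $\mu_s-m_s$ contributes at most $C\mathcal R(s)$.

For each $i$, the field $(\dv\xi_i)X+(\xi_i\cdot D)X-(\dv X)\xi_i-(X\cdot D)\xi_i$ is divergence free, so its flux through $\partial^*\Omega_i$ vanishes. After we add these fluxes, the integrand against $m_s$ becomes
\begin{multline*}
-(V+\dv\xi)(V-X\cdot\nu)+(1-\xi\cdot\nu)\dv X-(\nu-\xi)\cdot DX(\nu-\xi)\\
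-(\nu-\xi)\cdot\big((\partial_t+X\cdot D)\xi+(DX)^{\mathsf T}\xi\big)-\tfrac12(\partial_t+X\cdot D)|\xi|^2 .
\end{multline*}
The first term is at most $\frac14(\dv\xi+X\cdot\nu)^2$. By \eqref{calib}, $\rho^2+|\nu-\xi|^2\le C(1-\xi\cdot\nu)$, and so the whole expression is at most $C(1-\xi\cdot\nu)$. Gronwall's lemma gives $\mathcal R\equiv0$.

Hence $\mu_t=m_t$, and $D\chi_i=0$ inside the phases of $\bar\chi$. By (iv), $\chi$ is constant on each of their space-time components, so $\chi=\bar\chi$. The limit is therefore independent of the subsequence.
\end{proof}

\section{The flatness}

Fix $n\ge1$ and write $u=u^n$. For a small constant $c_0\in(0,\frac12)$, define the discrete front
\[
\Sigma=\{x:\max_i\eta_\eps*\chi_i(x)\le1-c_0\}.
\]
If $x\in\Sigma$, the integral of $d$ over $B_\eps(x)\times B_\eps(x)$ is at least $c\eps^{2N}$. Hence \eqref{transl} implies that
\begin{equation}\label{cover}
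\Sigma\text{ is covered by }C\eps^{1-N}\text{ balls of radius }\eps .
\end{equation}

Let $\bar u(x)=p_i$, where $i$ is the least index maximizing $\eta_\eps*\chi_i(x)$. If $\dist(x,\Sigma)>R\eps$, then $\eta_\eps*\chi_i>1-c_0$ throughout $B_{R\eps}(x)$. Since $P$ is positive and radially decreasing, $P\le CP*\eta$. Therefore
\[
J*(1-\chi_i)(x)\le C\Big(c_0+\int_{|z|>R}P\Big).
\]
We fix $c_0$ and $R$ so that this is at most $\frac14$. Then \eqref{major} gives $u^{n+1}(x)=\bar u(x)$ and
\begin{equation}\label{dust}
|u-\bar u|=|w^{n+1}|\le Cg^{n+1}\qquad\text{where }\dist(\cdot,\Sigma)>R\eps .
\end{equation}

A \emph{flat profile} is a map $u_*$ which takes two distinct values $p,p'\in\cA$ on the two sides of a hyperplane meeting $\bar B_1$. We call $x$ \emph{$\delta$-flat} if, for some flat profile,
\[
\int_{B_{1/\delta}}|u(x+\eps z)-u_*(z)|\,dz\le\delta .
\]

The central estimate of the paper is the following.

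\begin{prop}\label{flat}
There are $a\in(0,1)$ and $\delta=\delta(\eps)\to0$ such that, for all $n\ge1$, the points of $\Sigma$ which are not $\delta$-flat can be covered by at most $\eps^{1-N+a}\Lambda_n$ balls of radius $\eps$.
\end{prop}

We need three lemmas. The first constructs the random triangle.

\begin{lem}\label{triangle}
For each unit vector $\nu$ there are random vectors $Z,Z'$ such that $Z$, $Z'$ and $Z'-Z$ have the respective densities
\[
2\gamma\,\mathbf 1_{\{z\cdot\nu<0\}},\qquad2\gamma\,\mathbf 1_{\{z\cdot\nu>0\}},\qquad2(z\cdot\nu)^2\gamma\,\mathbf 1_{\{z\cdot\nu>0\}} .
\]
The pair has a continuous positive density on $\{z\cdot\nu<0<z'\cdot\nu\}$.
\end{lem}

\begin{proof}
Let $G,G'$ be jointly Gaussian standard vectors in $\nu^\perp$ with cross covariance $\frac12I$. Then $G'-G$ is standard too. Let $\gamma_1$ be the one-dimensional Gaussian density. Independently of $G,G'$, let $(s,t)$ have density $2(s+t)\gamma_1(s+t)$ on $(0,\infty)^2$. Then $s$ and $t$ have density $2\gamma_1$, and $s+t$ has density $2r^2\gamma_1(r)$. Take $Z=G-s\nu$ and $Z'=G'+t\nu$.
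\end{proof}

The expected defect in the triangle inequality is
\[
\Delta_{\nu,\lambda}(x)=\mathbb E\big[d(x,x+\lambda\eps Z)+d(x,x+\lambda\eps Z')-d(x+\lambda\eps Z,x+\lambda\eps Z')\big]\ge0 .
\]
Fix a compact interval $I_0\subset(0,\infty)$ with $\pi(I_0)>0$.

\begin{lem}\label{rigid}
For each $\delta>0$ there is $R_\delta\ge1$ such that, if $x\in\Sigma$ is not $\delta$-flat, then
\[
\int_{B_{R_\delta\eps}(x)}\Delta_{\nu,\lambda}\ge\eps^N/R_\delta\qquad\text{for all }|\nu|=1\text{ and }\lambda\in I_0 .
\]
\end{lem}

\begin{proof}
We may take $\eps=1$, $x=0$ and $\nu=e_N$. If the claim fails, there are partitions $\chi^{(l)}$ and numbers $\lambda_l\in I_0$ for which $0\in\Sigma$ is not $\delta$-flat, while $\int_{B_l}\Delta_{e_N,\lambda_l}\to0$. Let $\chi$ be a weak-$*$ limit of the $\chi^{(l)}$.

Take compact sets $F_1,F_2,F_3$, each lying strictly below the next in the $x_N$ direction. By \eqref{sigma}, the defect of a triangle is at least $c$ if the phase at its middle vertex differs from the phases at both other vertices. The positivity of the density in Lemma~\ref{triangle} then gives
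\[
\int_{F_1}\chi_i\int_{F_2}\chi_j\int_{F_3}\chi_k=0\qquad\text{if }j\notin\{i,k\}.
\]

Let $S_i\subset\R$ be the closure of the set of heights of the points of $\supp\chi_i$. These sets cover $\R$ and have no isolated points. Taking $i=k$ shows that no $S_j$ with $j\ne i$ meets the interior of the convex hull of $S_i$. So the nonempty $S_i$ are nondegenerate intervals with disjoint interiors. Taking $i,j,k$ distinct shows that there are at most two of them.

Thus $\chi$ is a single phase or a partition into two half-spaces. In particular, the convergence is strong in $L^1_{\rm loc}$. The condition $0\in\Sigma$ passes to the limit, so $\chi$ is a flat profile. Then $0$ is $\delta$-flat for large $l$, a contradiction.
\end{proof}

The third lemma provides the test fields. The upper bound on $DY$ matters, because the stress is nonnegative only up to an error.

\begin{lem}\label{MA}
Let $k\ge1$, and let $F\subset B_r\subset\R^k$ be compact with $|F|<v\le c(k)r^k$. There is a smooth field $Y$ on $B_r$ such that $DY$ is symmetric,
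\[
0\le DY\le I,\qquad|Y|\le C(k)v^{1/k},
\]
and the largest eigenvalue of $DY$ is at least $\frac12$ on $F$.
\end{lem}

\begin{proof}
By scaling, let $r=1$. Choose a smooth $\beta:\R^k\to(0,1]$ with $\beta=1$ on $F$ and $\int\beta<v$. If $k=1$, take $Y(y)=\int_0^y\beta$. Otherwise let $\varphi$ be a smooth convex solution of
\[
\det D^2\varphi=\beta(x+D\varphi)\ \text{ in }B_3,\qquad\varphi=0\ \text{ on }\partial B_3 .
\]
The map $\Phi=\mathrm{Id}+D\varphi$ is injective and $\det D\Phi\ge1$. Hence
\[
|D\varphi(B_3)|=\int_{B_3}\beta\circ\Phi\le\int\beta<v .
\]
The set $D\varphi(B_3)$ contains a ball of radius $\frac16\max|\varphi|$, so $\max|\varphi|\le Cv^{1/k}$. By convexity, $|D\varphi|\le Cv^{1/k}\le1$ in $\bar B_2$.

For $y\in B_1$, the map $x\mapsto y-D\varphi(x)$ has a fixed point in $\bar B_2$. Thus $B_1\subset\Phi(\bar B_2)$, and we may define
\[
Y(y)=y-\Phi^{-1}(y)=D\varphi(\Phi^{-1}(y)).
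\]
Then $DY=I-(I+D^2\varphi)^{-1}$. If $y\in F$, then $\det D^2\varphi=1$ at $\Phi^{-1}(y)$, so $D^2\varphi$ has an eigenvalue at least $1$ there. All the claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flat}]
Let $L=\eps^{-1/(2N)}$ and $F=\Sigma+\bar B_{L\eps}$. By \eqref{cover}, $|F|\le CL^N\eps=CL^{-N}$. Lemma~\ref{MA}, applied in $B_{R_0+2}$, gives a field $Y$ with $|Y|\le C/L$. Take a cutoff $\psi\ge0$ supported in that ball and equal to $1$ on $B_{R_0+1}$. The field $X=\eta_{L\eps}*(\psi Y)$ satisfies
\[
|X|\le C/L,\qquad|DX|\le C,\qquad|D^2X|\le C/(L\eps).
\]

Let $T'$ be the part of \eqref{stress} with $\lambda\le L^{1/4}$. By \eqref{mix} and \eqref{transl}, $\|T-T'\|_1\le CL^{-b/4}$. The term $Y\otimes D\psi$ contributes at most $C/L$ to $\int T':DX$. Hence \eqref{freeze} and \eqref{EL} give
\begin{equation}\label{upper}
\int\psi\,(\eta_{L\eps}*T'):DY\le CL^{-b/4}\Lambda_n .
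\end{equation}

Next we bound the stress from below. Fix $y$, a unit vector $\nu$ and $\lambda\le L^{1/4}$, and put $\zeta=\eta_{L\eps}(y-\cdot)$. By Lemma~\ref{triangle}, the first two terms of $\Delta_{\nu,\lambda}(x)$ add up to
\[
2\int d(x,x+\lambda\eps z)\gamma(z)\,dz .
\]
The integral of $\zeta(x)\,\mathbb E\,d(x+\lambda\eps Z,x+\lambda\eps Z')$ equals
\[
\frac12\mathbb E\int\Big[\zeta(x-\lambda\eps Z)\,d\big(x,x+\lambda\eps(Z'-Z)\big)+\zeta(x-\lambda\eps Z')\,d\big(x,x-\lambda\eps(Z'-Z)\big)\Big]dx .
\]
If both translates of $\zeta$ are replaced by $\zeta(x)$, this becomes
\[
\iint\zeta(x)\,d(x,x+\lambda\eps z)(z\cdot\nu)^2\gamma(z)\,dz\,dx .
\]
When $|Z|,|Z'|\le L^{1/4}$, the replacement changes $\zeta$ by at most $CL^{-1/2}\eta_{3L\eps}(y-x)$. The complementary event has probability at most $Ce^{-c\sqrt L}$. We integrate in $\lambda$ and compare with \eqref{stress}. Since $\Delta_{\nu,\lambda}\ge0$, we obtain
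\begin{equation}\label{positive}
(\eta_{L\eps}*T')(y)\,\nu\cdot\nu\ge\kappa\int_{I_0}\eta_{L\eps}*\Delta_{\nu,\lambda}(y)\,d\pi(\lambda)-\mathcal E(y),
\end{equation}
where
\[
\mathcal E(y)=\frac{C\kappa}{\sqrt L}\iiint\eta_{3L\eps}(y-x)\,d(x,x+\lambda\eps z)|z|^2\gamma(z)\,dz\,dx\,d\pi+C\kappa e^{-c\sqrt L}.
\]
This error does not depend on $\nu$, and $\int\psi\,\mathcal E\le CL^{-1/2}$ by \eqref{transl}.

At each $y$, apply \eqref{positive} to the eigenvectors of $DY(y)$. The eigenvalues lie in $[0,1]$, and one of them is at least $\frac12$ on $F$. So \eqref{upper} yields
\begin{equation}\label{small}
\int_F\ \inf_{|\nu|=1}\ \kappa\int_{I_0}\eta_{L\eps}*\Delta_{\nu,\lambda}(y)\,d\pi(\lambda)\,dy\le CL^{-b/4}\Lambda_n .
\end{equation}

Suppose that $4R_\delta\le L$. Take a maximal disjoint family of balls $B_{R_\delta\eps}(x_l)$ centered at points of $\Sigma$ which are not $\delta$-flat. By Lemma~\ref{rigid}, the integrand in \eqref{small} is at least
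\[
c\,(L\eps)^{-N}\eps^{N-1}R_\delta^{-1}\,\#\{l:|y-x_l|<L\eps/4\}.
\]
The family therefore has at most $CR_\delta\eps^{1-N}L^{-b/4}\Lambda_n$ members. By maximality, the points in question are covered by $CR_\delta^{N+1}\eps^{1-N+b/(8N)}\Lambda_n$ balls of radius $\eps$. Take $a=b/(16N)$, and let $\delta(\eps)\to0$ so slowly that $4R_\delta\le L$ and $CR_\delta^{N+1}\le\eps^{-a}$.
\end{proof}

\section{The consistency}

From now on, flat means $\delta(\eps)$-flat. For $k=1,2,3$, let $\cB_k$ be the open $k\eps|\ln\eps|$-neighborhood of the set of points of $\Sigma$ which are not flat. By a cube we mean a cube of a fixed grid of side $\eps$. Proposition~\ref{flat} implies that
\begin{equation}\label{bad}
\cB_3\text{ meets at most }\eps^{1-N+a/2}\Lambda_n\text{ cubes.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{static}]
\emph{Step 1: replacing the front by a surface.} Let
\[
\varrho=\tfrac1{10}\,\eps\min\{\delta^{-1/(2N)},|\ln\eps|\},
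\]
so that $\varrho\to0$ and $\varrho/\eps\to\infty$. Let $y$ be flat. In $B_{10\varrho}(y)$, after rescaling by $\eps$, each $\eta_\eps*\chi_i$ is within $C\delta$ in $C^1$ of the corresponding function for the flat profile. By the implicit function theorem, $\bar u$ takes exactly two values in this ball. They are separated by a smooth graph over the hyperplane of the profile, of height at most $C\delta\eps$ and slope at most $C\delta$. In particular,
\[
\int_{B_{10\varrho}(y)}|u-\bar u|=o(\eps^N).
\]
Combining this with \eqref{cover}, \eqref{dust}, \eqref{bad} and \eqref{diss}, we get
\begin{equation}\label{clean}
\|u-\bar u\|_1=o(\eps).
\end{equation}

Let $\Gamma^h$ be the set of discontinuity points of $\bar u$ outside $\cB_1$. Its points belong to $\Sigma$, so they are flat. Let $\nu$ be its unit normal, and let $\sigma$ be the tension between the two values of $\bar u$ that it separates. Denote by $V^h$ the varifold of $\Gamma^h$ with multiplicity $\sigma$. The area of $\Gamma^h$ in any cube is at most $C\eps^{N-1}$. So its total area is bounded, and the area of $\Gamma^h\cap\cB_3$ tends to zero.

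We claim that, for fixed $z,z'$, and functions $\zeta^h$ with $|\zeta^h|\le C$ and $\eps\|D\zeta^h\|_\infty\to0$,
\begin{equation}\label{pairs}
\frac1\eps\int\zeta^h(x)\,d(x+\eps z',x+\eps z)\,dx-\int_{\Gamma^h}\zeta^h\sigma\,|(z-z')\cdot\nu|\,d\cH^{N-1}\to0 .
\end{equation}
We may take $z'=0$ and, by \eqref{clean}, replace $u$ by $\bar u$. Let $s(x)$ be the sum of $\sigma$ over the points of $\Gamma^h\cap[x,x+\eps z]$. By the area formula, $\eps^{-1}\int\zeta^hs$ differs from the surface integral by $o(1)$.

For a.e.\ $x\notin\cB_2$, we have $s(x)\ge|\bar u(x)-\bar u(x+\eps z)|^2$, with equality unless the segment meets $\Gamma^h$ at least twice. In that case the intersection points lie on one graph of slope $C\delta$, so $|z\cdot\nu|\le C\delta|z|$ at each of them. By the area formula, such $x$ contribute $o(\eps)$ to $\int s$. The points of $\cB_2$ contribute $o(\eps)$ to both volume integrals, by \eqref{bad}. This proves \eqref{pairs}.

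By \eqref{transl} and dominated convergence, we may integrate \eqref{pairs} against any finite signed measure in $(z,z')$ with finite first moment. The densities $\mu^n$ and $T$, the density of $Q^n$, and
\[
A^n(x)=-2\kappa h\iint d(x-y,x-y')\,DK(y)\otimes DK(y')\,dy\,dy'
\]
all have this form. Integration by parts and \eqref{scale} give
\begin{gather*}
\kappa\int|z\cdot\nu|\,J=1,\qquad\kappa\int|z\cdot\nu|\,(2JI+DJ\otimes z)=I-\nu\otimes\nu,\\
-2\kappa h\iint|(y-y')\cdot\nu|\,DK(y)\otimes DK(y')=2\kappa h\int|z\cdot\nu|\,D^2J=\nu\otimes\nu .
\end{gather*}

Pass to a subsequence along which $V^h\to V$ and $|f^n|\,dx\to\omega$. Then $V$ has weight $\mu$, and \eqref{three} holds with the right sides read as integrals against $V$. Moreover, \eqref{freeze} and \eqref{EL} give
\begin{equation}\label{almost}
\delta V^h(X)=\int f^n\cdot X+o(1),\qquad\text{uniformly for }|DX|\le C,\ |D^2X|\le C/\varrho .
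\end{equation}
In particular, $V$ has bounded first variation. It remains to show that $V$ is rectifiable with density in $\Theta$. It is then determined by $\mu$, so \eqref{three} holds along the whole sequence.

\emph{Step 2: rectifiability.} At $\mu$-a.e.\ point, which we take as the origin, there is $C_0$ such that, for small $r$,
\begin{equation}\label{generic}
\omega(\bar B_r)\le C_0\,\mu(\bar B_r),\qquad r^N\le C_0\,\mu(\bar B_r).
\end{equation}
Suppose that the lower $(N-1)$-density of $\mu$ vanishes there. Then there are radii $r\to0$ with
\begin{equation}\label{double}
\theta_r:=r^{1-N}\mu(\bar B_{3r})\to0,\qquad\mu(\bar B_{3r})\le3^{N+1}\mu(\bar B_r).
\end{equation}
Indeed, as long as the second condition fails, we replace $r$ by $r/3$. This decreases $\theta_r$, and by \eqref{generic} the process stops.

Fix such an $r$. Let $F$ be the closed $\varrho$-neighborhood of $(\Gamma^h\cap B_{3r/2})\setminus\cB_2$. Around each point of the latter set, $\Gamma^h$ has area at least $c\varrho^{N-1}$ in the ball of radius $\varrho$. By a covering argument, for small $h$ the projection $F_j$ of $F$ onto $e_j^\perp$ has measure at most $C\theta_rr^{N-1}$.

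Apply Lemma~\ref{MA} to $F_j$, in dimension $N-1$ and in the ball of radius $2r$. Regard the resulting field $Y_j$ as a field on $B_{2r}\subset\R^N$ which is independent of $x_j$ and orthogonal to $e_j$. Then $Y=\sum_jY_j$ satisfies
\[
0\le DY\le NI,\qquad|Y|\le Cr\,\theta_r^{1/(N-1)} .
\]
Given a unit vector $\nu$, choose $j$ with $\nu_j^2\ge1/N$. At a point of $F$ we have $DY_j\ge\frac12\tau\otimes\tau$ for some unit vector $\tau\perp e_j$. Therefore
\[
(I-\nu\otimes\nu):DY\ge\frac1{2N}\qquad\text{on }F .
\]
Let $\psi\ge0$ be a cutoff supported in $B_{2r}$, equal to $1$ on $B_{3r/2}$, with $|D\psi|\le C/r$. Use $X=\eta_\varrho*(\psi Y)$ in \eqref{almost} and let $h\to0$. We obtain
\[
\mu(\bar B_r)\le C\theta_r^{1/(N-1)}\big(\mu(\bar B_{3r})+r\,\omega(\bar B_{3r})\big).
\]
For small $r$ this contradicts \eqref{generic} and \eqref{double}. So the lower density is positive $\mu$-a.e., and $V$ is rectifiable by Allard's theorem.

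\emph{Step 3: quantization.} Take a point where \eqref{generic} holds and the blow-ups of $V$ converge to a plane with multiplicity $\theta$. We may assume that the plane is $\{x_N=0\}$. Dilate by $1/r$, let $r\to0$, and choose $h=h(r)$ sufficiently small. Keeping the same notation after the dilation, we can arrange the following:
\begin{itemize}
\item $V^h$ converges locally to $\theta$ times the plane, and $\varrho\to0$;
\item the projection of $\cB_3$ onto the plane has measure $o(1)$;
\item $\delta V^h(X)=o(1)$, uniformly for $X$ supported in $B_2$ with $|DX|\le C$ and $|D^2X|\le C/\varrho$.
\end{itemize}
The last property follows from \eqref{almost}, since $r^{2-N}\omega(\bar B_{2r})\to0$.

Primes will denote objects in $\R^{N-1}$. Let $\psi\in C_c^\infty(-1,1)$ be nonnegative and equal to $1$ on $[-\frac12,\frac12]$. Define
\[
\theta^h(x')=\int_{\Gamma^h}\sigma\,\psi(y_N)\,|\nu_N|\,\eta'_\varrho(x'-y')\,d\cH^{N-1}(y).
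\]
Then $\theta^h\to\theta$ weakly as measures. For $Y\in C_c^\infty(B_1';\R^{N-1})$, use the field $X=\psi(x_N)\,(\eta'_\varrho*Y)(x')$. Since $\int_{\Gamma^h\cap B_2}|\nu'|\to0$, we get
\[
\Big|\int\theta^h\dv Y\Big|\le o(1)\|DY\|_\infty .
\]
By the Hahn--Banach theorem, $D\theta^h=\dv S$ in $B_1'$ for a matrix measure $S$ of mass $o(1)$. After a further mollification, which changes $\theta^h$ uniformly by $o(1)$, we may assume that $S$ is smooth in $B'_{3/4}$. For a cutoff $\zeta$ supported there,
\[
\zeta\theta^h=\Delta^{-1}\dv\dv(\zeta S)+\Delta^{-1}\dv\big(\theta^hD\zeta-S\,D\zeta\big).
\]
The first term tends to zero in measure, by the weak $(1,1)$ estimate for singular integrals. The operator $\Delta^{-1}\dv$ has a locally integrable kernel, so the second term tends to $\theta\zeta$ in $L^1_{\rm loc}$. Thus $\theta^h\to\theta$ in measure on $B'_{1/2}$.

Call $x'\in B'_{1/2}$ exceptional if the cylinder $B'_\varrho(x')\times(-1,1)$ meets $\cB_2$, or contains a point of $\Gamma^h\setminus\cB_2$ with $|y_N|>\frac14$ or $|\nu_N|<\frac12$. Within distance $\varrho$ of such a point, $\Gamma^h$ has area at least $c\varrho^{N-1}$, and there $|y_N|>\frac15$ or $|\nu_N|<\frac23$. The part of $\Gamma^h\cap B_2$ with either property has area $o(1)$. By a covering argument, the exceptional points have measure $o(1)$.

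If $x'$ is not exceptional, Step~1 shows that the part of $\Gamma^h$ in its cylinder is a finite disjoint union of graphs over the whole of $B'_\varrho(x')$. On each graph $\sigma$ is constant and $\psi=1$. Hence $\theta^h(x')\in\Theta$. Since $\Theta$ is closed, $\theta\in\Theta$.
\end{proof}

We turn to the flux of energy.

\begin{proof}[Proof of Proposition~\ref{balance}]
Write $u=u^n$, $v=u^{n+1}$ and $V=K*v$, and drop the index $n+1$ from $w,W,g,\ell,q,f$. The sets $\Sigma$ and $\cB_k$ are those of $u$. We have
\[
\tilde e^{n+1}-\tilde e^n=2\kappa\big(-g-|W|^2+2V\cdot W-2v\cdot J*w\big),
\]
and therefore
\begin{equation}\label{exact}
\int\zeta(\tilde e^{n+1}-\tilde e^n)=-h\int\zeta(\ell+q)+4\kappa\int W\cdot\big(\zeta V-K*(\zeta v)\big).
\end{equation}
Taylor's formula for $\zeta$ and \eqref{decay} give, uniformly in $x$,
\[
\zeta V-K*(\zeta v)=-h\,DV\,D\zeta+\eps\,\Xi+O(\eps^{1+b}),\qquad
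\Xi=\frac1\eps\sum_j\partial_j\zeta\,(z_jK+h\,\partial_jK)*v .
\]
The function $\Xi$ is bounded, because $\alpha>1$. The first term on the right contributes $-h\int f\cdot D\zeta$ to \eqref{exact}. Split $w=w'+w''$, with $w''=w\mathbf 1_{\cB_1}$. It suffices to prove that
\begin{equation}\label{goal}
\|w'\|_1\le Ch\Lambda_n,\qquad\int w'\cdot K*\Xi=o(h)\Lambda_n,\qquad\|K*w''\|_1=o(h)\Lambda_n .
\end{equation}

\emph{The first estimate.} Call a cube active if it meets $\Sigma+\bar B_{R\eps}$ and is not contained in $\cB_1$. By \eqref{cover} there are at most $C\eps^{1-N}$ active cubes. Outside them, $|w'|\le Cg$ by \eqref{dust}.

An active cube lies within $C\eps$ of a flat point. Let $u_*$ be the profile at that point, written in the original variables. Let $\eps t$ be the signed distance to its hyperplane, so that $u_*=p$ for $t<0$ and $u_*=p'$ for $t>0$. After rescaling by $\eps$, $J*u$ is within $o(1)$ in $C^1$ on the cube of
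\[
p+(p'-p)\,\phi(t),\qquad\phi(t)=\int_{\{z_1<t\}}P .
\]
Here $\phi'>0$ and $\phi(0)=\frac12$. By the strict triangle inequality and the identity in \eqref{major}, the squared distance from $J*u$ to any other point of $\cA$ exceeds the squared distance to $\{p,p'\}$ by at least $c$. Put
\[
s=|p-J*u|^2-|p'-J*u|^2 .
\]
Where $w\ne0$ in the cube, either $g\ge c$ or $g=|s|$. Also, $s$ is within $o(1)$ of $|p-p'|^2(2\phi(t)-1)$ in the rescaled $C^1$ norm. So, on an active cube and for $0<\tau\le1$,
\begin{equation}\label{layer}
|w||s|\le Cg,\qquad|t|\le C|s|+o(1),\qquad|\{|s|<\tau\}|\le C\tau\eps^N .
\end{equation}
If a set $O$ meets $\mathcal N$ active cubes, then \eqref{layer} and \eqref{diss} give
\begin{equation}\label{L1}
\int_O|w'|\le C\tau\eps^N\mathcal N+C\tau^{-1}\eps^3\Lambda_n .
\end{equation}
The choice $O=\R^N$ and $\tau=\eps$ proves the first estimate in \eqref{goal}.

\emph{The second estimate.} By \eqref{major}, $v$ is also within $o(1)$ of $u_*$ in $L^1_{\rm loc}$, at scale $\eps$ around an active cube. Since $K*(z_jK)=\frac12z_jJ$, we have on that cube
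\[
K*\Xi=\frac1\eps\sum_j\partial_j\zeta\,\big(\tfrac12z_jJ+h\,\partial_jJ\big)*u_*+o(1).
\]
Each function $\eps^{-1}(\frac12z_jJ+h\,\partial_jJ)*u_*$ is uniformly Lipschitz in $t$. If $\nu$ is the direction in which $t$ increases, its value at $t=0$ is
\[
(p'-p)\,\nu_j\Big(-\frac{c_1}4+\frac{hc_2}{\eps^2}\Big).
\]
This vanishes by the choice of $h$ in \eqref{scale}. Hence $|K*\Xi|\le C|s|+o(1)$ on active cubes. By \eqref{layer} and \eqref{dust}, it follows that
\[
|w'|\,|K*\Xi|\le Cg+o(1)|w'|\qquad\text{in }\R^N .
\]
The second estimate now follows from the first and \eqref{diss}.

\emph{The third estimate.} Like $J$, the kernel $K$ is a mixture of Gaussians. Let $K_1$ be the part of the mixture with standard deviation at most $\eps$, and let $K_2=\eps^{-N}\gamma(\cdot/\eps)$. Then $K=K_1+K_2*\vartheta$ for a nonnegative measure $\vartheta$ of mass at most $1$. So it is enough to bound $\|K_i*w''\|_1$ for $i=1,2$.

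Both kernels satisfy $0\le\widehat K_i\le C\widehat K$, so $\|K_i*w\|_2\le C\|W\|_2$. Both have mass $O(\eps^3)$ outside $B_{\eps|\ln\eps|}$. Writing $w''=w-w'$ inside $\cB_2$, we obtain
\[
\|K_i*w''\|_1\le C|\cB_2|^{1/2}\|W\|_2+\int_{\cB_3}|w'|+C\eps^3 .
\]
We bound the first term by \eqref{bad} and \eqref{diss}. For the second we use \eqref{bad} and \eqref{L1} with $\tau=\eps^{1-a/4}$. Each is at most $C\eps^{2+a/4}\Lambda_n$. This completes the proof of \eqref{goal}.
\end{proof}

\end{document}
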